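\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
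\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\DeclareMathOperator{\rea}{Re}
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\dv}{div}

\title[A continuum of blow-up rates for NLS]{A continuum of blow-up rates for the focusing nonlinear Schr\"odinger equation with homogeneous or spatially growing nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finite time blow-up solutions to $i\partial_tu+\Delta u=-|x|^b|u|^{p-1}u$ whose singularity is governed by the compressible Euler equations with negative pressure. For $b=0$, they exist in every dimension and for every mass-supercritical power up to the energy-critical one, and their blow-up rates fill an interval. For the cubic equation in three dimensions, every rate $\|\nabla u(t)\|_{L^2}\sim (T^*-t)^{-\gamma}$ with $\frac14<\gamma<\frac35$ occurs. This establishes the quasiclassical weak collapses predicted by Zakharov and Kuznetsov in 1986. For $b\geq0$ and $p>5$, we obtain radial solutions of arbitrarily small mass which blow up on the unit sphere, again with a continuum of rates. The main obstacle is a modulational instability that grows faster than any power of $(T^*-t)^{-1}$. We overcome it by solving the linearized equation as a space-time problem, using a virial multiplier transported by the Euler flow and unique continuation.
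\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper is concerned with the formation of singularities for the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=-|x|^b|u|^{p-1}u,\qquad x\in\R^N,
\end{equation}
where $b\geq0$ and $p>1$. We work in the space $H^1_{\bf r}(\R^N)$ of radial $H^1$ functions (even functions if $N=1$). The case $b=0$ is the standard model of wave collapse, and its Cauchy theory can be found in \cite{Caz}. The spatially growing case $b>0$ was studied by Chen and Guo \cite{CG} and by Dinh, Majdoub, and Saanouni \cite{DMS}. The latter authors proved local well-posedness in $H^1_{\bf r}(\R^N)$ for
\begin{equation}\label{range}
N\geq2,\qquad p\geq1+\frac{2b}{N-1},\qquad p\leq\frac{N+2+2b}{N-2}\ \text{ if }N\geq3.
\end{equation}
In the mass-supercritical regime $p>1+\frac{4+2b}{N}$, they also gave criteria for finite time blow-up, assuming that $p\leq5$ or that the variance is finite.

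These criteria come from the virial method of Glassey \cite{Gla} and Ogawa and Tsutsumi \cite{OT}. For $b=0$, that method has recently been freed from symmetry and decay assumptions in a range of powers \cite{Yang,LY}. It does not tell what the singularity looks like, and only a few mass-supercritical singularities have been described. For $b=0$ and energy-subcritical powers, the examples known to us are of three types.
\begin{itemize}
\item Self-similar blow-up, near the mass-critical power \cite{MRS1,BMR} and, with computer assistance, in cases including the cubic equation in $\R^3$ \cite{DS,DF}.
\item Standing rings, which carry a mass-critical singularity in the normal directions \cite{Rap,RS,HR,Zwi}.
\item Collapsing rings, for $N\geq2$ and $p<5$ \cite{MRS2,HPR}.
\end{itemize}
For given $N$ and $p$, each type has a single blow-up rate. For the cubic equation in $\R^3$, the growth exponents of $\|\nabla u(t)\|_{L^2}$ are $\frac14$, $\frac12$ (with a log-log correction), and $\frac23$. Families of rates are known for certain energy-supercritical equations \cite{MRR,Li}. For $b>0$, we do not know of any mass-supercritical example with known asymptotics.

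A different mechanism was proposed by Zakharov and Kuznetsov \cite{ZK}. Take $b=0$, work in $\R^n$, and write $u=ae^{i\varphi}$. If the quantum pressure $\Delta a/a$ is dropped, one is left with
\begin{equation}\label{Euler}
\partial_t\varphi+|\nabla\varphi|^2=a^{p-1},\qquad \partial_ta+2\nabla\varphi\cdot\nabla a+a\Delta\varphi=0.
\end{equation}
This is the Euler system for a gas with negative pressure. Placing the blow-up time at $t=0$, we consider solutions of the form
\begin{equation}\label{ss}
a_0(t,y)=|t|^{-\alpha}A\big(y/|t|^\beta\big),\qquad \varphi_0(t,y)=|t|^{2\beta-1}\varphi_0\big(-1,y/|t|^\beta\big),\qquad \alpha:=\frac{2(1-\beta)}{p-1}.
\end{equation}
The quantum pressure is formally negligible, and the mass of the core tends to zero, exactly when
\begin{equation}\label{beta}
\beta_n:=\frac{4}{4+n(p-1)}<\beta<\frac12 .
\end{equation}
This interval is nonempty if and only if $p>1+\frac4n$. For $n=p=3$, such quasiclassical weak collapses were predicted in \cite{ZK} by formal arguments. Self-similar solutions to \eqref{Euler} were constructed rigorously by Cao-Labora, G\'omez-Serrano, Shi, and Staffilani \cite{CGSS}, as candidates for blow-up profiles.

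For the defocusing equation, the passage from Euler profiles to Schr\"odinger singularities was achieved by Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS}. There the Euler system is hyperbolic. The system \eqref{Euler} is elliptic, so its Cauchy problem is ill-posed \cite{Met}, and the general results on the focusing semiclassical limit concern analytic data and short times \cite{Ger,Tho}. Around \eqref{ss}, the modulational instability has growth rate $|t|^{2\beta-2}$. Gronwall's inequality therefore loses a factor $\exp(C|t|^{2\beta-1})$, which no expansion in powers of $|t|$ can compensate. To our knowledge, it has remained open whether any solution to \eqref{NLS} follows \eqref{ss}.

Our purpose is to show that the whole range \eqref{beta} is realized. Below, $A$ is the smooth positive radial profile given by Proposition \ref{prop-euler}, and
\begin{equation}\label{gamma}
\gamma:=(1-\beta)\frac{p+1}{p-1}-\frac{n\beta}{2}.
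\end{equation}

\begin{theorem}[Blow-up at a point]\label{theo-point}
Let $b=0$, $N\geq1$, $p>1+\frac4N$, and $p\leq\frac{N+2}{N-2}$ if $N\geq3$. Set $n=N$ and $y=x$. For every $\beta$ satisfying \eqref{beta}, there exist $T>0$ and a solution $u\in C([-T,0),H^1_{\bf r}(\R^N))$ to \eqref{NLS} with the following properties as $t\nearrow0$.
\begin{itemize}
\item[(i)] $|t|^{\gamma}\|\nabla u(t)\|_{L^2}$ converges to a positive constant.
\item[(ii)] As a function of $y/|t|^\beta$, the rescaled modulus $|t|^\alpha|u(t)|$ converges to $A$ in $L^2_{\rm loc}(\R^n)$.
\item[(iii)] $u(t)$ converges to a compactly supported function $u^*$ in $L^2(\R^N)$, and in $H^1$ outside any neighborhood of $\{y=0\}$. Moreover, $|y|^{\alpha/\beta}|u^*|$ has a positive limit as $y\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
With $s_c=\frac N2-\frac2{p-1}$, the exponent $\gamma$ takes all values in the interval
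\[
\frac{1-s_c}{2}<\gamma<\frac{N(p-1)}{4+N(p-1)},
\]
whose left endpoint is the self-similar rate. For $N=p=3$, this is $\frac14<\gamma<\frac35$.
\end{remark}

The one-dimensional profiles can also be placed on a sphere. This gives singularities for the spatially growing nonlinearity.

\begin{theorem}[Blow-up on a sphere]\label{theo-sphere}
Let $b\geq0$ and $p>5$ satisfy \eqref{range}. Set $n=1$ and $y=|x|-1$. For every $\beta\in\big(\frac4{p+3},\frac12\big)$, there exist $T>0$ and a solution $u\in C([-T,0),H^1_{\bf r}(\R^N))$ to \eqref{NLS} satisfying {\rm(i)--(iii)}. Its mass can be taken arbitrarily small. In particular, every rate
\[
\frac{p+3}{4(p-1)}<\gamma<\frac{p-1}{p+3}
\]
is attained by a solution which blows up exactly on the unit sphere.
\end{theorem}

\begin{remark}
The range $p>5$ is the one excluded from the blow-up theorems of \cite{DMS}. For $b=0$, blow-up on a sphere was proved for $p=5$ in \cite{Rap,RS}. For $p>5$, standing rings with a self-similar profile were studied formally and numerically in \cite{BFG}.
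\end{remark}

For algebraic nonlinearities, no upper bound on $p$ is needed, and the rates are not caused by roughness of the data.

\begin{theorem}[Odd powers]\label{theo-odd}
Let $b=0$, let $p$ be an odd integer, and let $k>\frac N2$ be an integer. Let either $(n,y)=(N,x)$, or $N\geq2$ and $(n,y)=(1,|x|-1)$. Assume that $p>1+\frac4n$. For every $\beta$ satisfying \eqref{beta}, there exist $T>0$ and a radial solution $u\in C([-T,0),H^k(\R^N))$ to \eqref{NLS} which satisfies {\rm(ii)} with locally uniform convergence, {\rm(iii)}, and, if $\gamma>0$, also {\rm(i)}.
\end{theorem}

\begin{remark}
We make no claim of stability, and we expect these solutions to be highly unstable. The endpoint $\beta=\beta_n$, which is the strong collapse of \cite{ZK}, is not covered.
\end{remark}

Let us describe the proof. We give up the Cauchy problem for the linearized operator and look for any right inverse on a space-time neighborhood of the singularity. By duality, as in the theory of local solvability \cite[Chapter 26]{Hor}, this amounts to an estimate for compactly supported functions. In the frame of the fluid, the dispersion relation is $\omega^2=|\xi|^2(|\xi|^2-c)$ with $c=(p-1)a^{p-1}$. The unstable modes have non-real $\omega$, so they are elliptic in space-time and do no harm. The radial waves with real $\omega$ never stop relative to the fluid, and we control them with a virial multiplier written in Lagrangian coordinates. The remaining low frequencies are removed by unique continuation for the linearization of \eqref{Euler}. The resulting inverse loses only a fixed power of the distance to the singularity.

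To pass to $\R^N$, we integrate backward from the blow-up time, in the spirit of \cite{Merle}, after adding a low-frequency term which makes the linearized energy coercive. Stabilization through low modes is an idea going back to \cite{FP}. The added term is smooth, and we cancel it exactly by means of the local construction.

The rest of the paper has four sections. Section \ref{S2} contains the Euler profiles and the approximate solutions. The right inverse is built in Section \ref{S3} and applied to the nonlinear problem near the singularity in Section \ref{S4}. The three theorems are proved in Section \ref{S5}.

\section{Approximate solutions}\label{S2}

In this section, we construct an approximate solution of arbitrarily high order. We treat together the case (P), where $(n,y)=(N,x)$ and $b=0$, and the case (S), where $(n,y)=(1,|x|-1)$. \emph{In case {\rm(P)}, all functions of $y$ are radial. In case {\rm(S)}, no symmetry in $y$ is imposed.}

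Let $\Gamma(z):=|z|^{p-1}z$, and let $\Gamma'(z)$ be its real-linear differential. If $\psi(t,y)$ is supported in $|y|\leq\frac12$ and $u=J\psi$, then
\begin{equation}\label{reduc}
i\partial_tu+\Delta u+|x|^b\Gamma(u)=J\cN(\psi),\qquad \cN(\psi):=i\partial_t\psi+\Delta_y\psi-V\psi+\kappa\Gamma(\psi).
\end{equation}
Here $J=\kappa=1$ and $V=0$ in case (P), while in case (S),
\[
J=|x|^{-\frac{N-1}2},\qquad V=\frac{(N-1)(N-3)}{4|x|^2},\qquad \kappa=|x|^bJ^{p-1}.
\]
In both cases, $V$ and $\kappa$ are smooth for $|y|\leq\frac12$, and $\kappa=1$ at $y=0$.

Fix $\beta$ as in \eqref{beta} and $r_0\in(0,\frac12]$. We write $\tau=-t$ and $\Pi=\{t\leq0\}\setminus\{(0,0)\}$. A function is \emph{homogeneous of degree $\sigma$} if $f(Rt,R^\beta y)=R^\sigma f(t,y)$ for all $R>0$. Define $d>0$ and $\lambda$ by
\[
t^2d^{-2}+|y|^2d^{-2\beta}=1,\qquad\lambda:=d^\beta.
\]
Then $d$ is smooth away from the origin and homogeneous of degree one, $|t|\leq d\approx|t|+|y|^{1/\beta}$, and $\lambda$ is Lipschitz in $y$. We denote by $S^\sigma$ the class of smooth functions on $\Pi\cap\{\tau\leq1,\ |y|\leq r_0/2\}$ such that $|\partial_t^l\nabla^jf|\lesssim_{l,j}d^{\sigma-l-\beta j}$ for all $l,j$.

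\subsection{Euler profiles}
The existence of profiles is not new (see \cite{ZK,CGSS}). We give a proof because we need their continuation across $t=0$ and a Lagrangian coordinate. Set
\[
r=|y|,\qquad v_0=2\nabla\varphi_0,\qquad c_0=(p-1)a_0^{p-1},\qquad D_0=\partial_t+v_0\cdot\nabla .
\]

\begin{proposition}\label{prop-euler}
There is a radial solution $(a_0,\varphi_0)$ to \eqref{Euler}, homogeneous of degrees $-\alpha$ and $2\beta-1$, which is real analytic and has $a_0>0$ in $\Pi':=\{t<\eps|y|^{1/\beta}\}\supset\Pi$ for some $\eps>0$. Moreover, there is a function $\Xi$ on $\Pi$ such that $\Xi/r$ is smooth, radial, positive, and homogeneous of degree $-2\alpha/n$, and
\begin{equation}\label{label}
D_0\Xi=0,\qquad \partial_r\Xi\approx d^{-2\alpha/n}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\nu=\frac{p-1}2$ and $W_0=\frac{2\alpha}n$. By \eqref{beta}, we have $0<W_0<\beta_n<\beta$. We set
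\[
2\partial_r\varphi_0=-\frac r\tau W(z),\qquad 2a_0^{p-1}=\frac{r^2}{\tau^2}Q(z),\qquad z=\log\frac{r}{\tau^\beta}.
\]
After differentiation of its first equation in $r$, the system \eqref{Euler} becomes
\[
(\beta-W)W'+Q'=-W(1-W)-2Q,\qquad(\beta-W)Q'-\nu QW'=-2Q(1-W/\beta_n),
\]
that is,
\begin{equation}\label{ode}
\begin{aligned}
\big((\beta-W)^2+\nu Q\big)W'&=-(\beta-W)W(1-W)+\nu nQ(W_0-W),\\
\big((\beta-W)^2+\nu Q\big)Q'&=-Q\big[2(\beta-W)(1-W/\beta_n)+\nu W(1-W)+2\nu Q\big].
\end{aligned}
\end{equation}
In terms of $s=e^{2z}$ and $\mathbf u=(W-W_0,sQ-2)$, this has the form $s\,\partial_s\mathbf u=\mathbf F(s,\mathbf u)$. Here $\mathbf F$ is analytic near zero, $\mathbf F(0,0)=0$, and $\partial_{\mathbf u}\mathbf F(0,0)={\rm diag}(-\frac n2,0)$. As no eigenvalue is a positive integer, the Briot--Bouquet theorem gives an analytic solution with $\mathbf u(0)=0$. It satisfies
\[
\big(1+\tfrac n2\big)\partial_sW|_{s=0}=-\frac{(\beta-W_0)W_0(1-W_0)}{4\nu}<0,
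\]
so it enters the region $\{0<W<W_0,\ Q>0\}$. This region is forward invariant by \eqref{ode}. Along the solution, $Q'\leq-C^{-1}Q$, and then $W'\leq-C^{-1}W+CQ$ once $Q\leq1$. Hence the solution is global and decays exponentially as $z\to\infty$.

Near $(0,0)$, the system reads $W'=-W/\beta+O(W^2+Q)$ and $Q'=Q(-2/\beta+O(W+Q))$, with analytic right-hand sides. Let $\xi=e^{-z/\beta}=\tau r^{-1/\beta}$. By the exponential decay, $Q/\xi^2$ has a positive limit as $\xi\to0$, and then $W/\xi$ has a finite limit. As functions of $\xi$, these two quotients solve a regular analytic system, so they extend analytically across $\xi=0$. Thus $v_0$ and $a_0>0$ are analytic in some $\Pi'$. The form $(a_0^{p-1}-|v_0|^2/4)\,dt+\frac12v_0\cdot dy$ is closed and homogeneous of degree $2\beta-1\neq0$. We take for $\varphi_0$ its homogeneous primitive.

Finally, the function $\int_0^ra_0^2(t,s)s^{n-1}ds$ is annihilated by $D_0$ and is homogeneous of degree $n(\beta-W_0)$. By Euler's identity, it is a constant multiple of $r^na_0^2(\beta-W)$. Thus $\Xi:=r\big(a_0^2(\beta-W)\big)^{1/n}$ satisfies $D_0\Xi=0$ and $\partial_r\Xi=\frac{\beta-W_0}{\beta-W}\frac\Xi r$.
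\end{proof}

\subsection{Higher order corrections}
Let $\sigma_0:=\min\{\beta,2-4\beta\}>0$.

\begin{proposition}\label{prop-app}
For every integer $m\geq1$, there is a smooth function $U$ on $\Pi\cap\{\tau\leq1\}$, supported in $|y|\leq r_0$, with the following properties.
\begin{itemize}
\item[(a)] For $|y|\leq r_0/2$, we have $U=ae^{i\varphi}$ with $\log(a/a_0)\in S^{\sigma_0}$, $\varphi-\varphi_0\in S^{2\beta-1+\sigma_0}$, and $\cN(U)/U\in S^0$.
\item[(b)] For $|y|\geq r_0/2$, all derivatives of $U$ and $\Gamma'(U)$ are bounded, and $|\nabla U|\lesssim_\theta|U|^{1-\theta}$ for every $\theta\in(0,1)$.
\item[(c)] $\|\cN(U)(t)\|_{H^m}\lesssim\tau^m$.
\end{itemize}
Moreover, for fixed $m$, we have $\|U(0)\|_{L^2}\to0$ as $r_0\to0$.
\end{proposition}

\begin{proof}
For $\Psi=\ell+i\varphi$, we have $\cN(e^\Psi)=e^\Psi\cM(\Psi)$, where
\begin{align*}
-\rea\cM(\Psi)&=\partial_t\varphi+|\nabla\varphi|^2-\kappa e^{(p-1)\ell}-\Delta\ell-|\nabla\ell|^2+V,\\
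\ima\cM(\Psi)&=\partial_t\ell+2\nabla\varphi\cdot\nabla\ell+\Delta\varphi.
\end{align*}

{\bf Step 1. Expansion at the singularity.} We look for formal series $\ell=\log a_0+\sum\ell_\sigma$ and $\varphi=\varphi_0+\sum\varphi_\sigma$. The index $\sigma$ runs over the positive numbers $j\beta+l(2-4\beta)$ with integers $j,l\geq0$. The terms $\ell_\sigma$ and $\varphi_\sigma$ are to be analytic in $\Pi'$ and homogeneous of degrees $\sigma$ and $2\beta-1+\sigma$. Expand $\kappa$ and $V$ at $y=0$, and collect the terms of degree $2\beta-2+\sigma$ in $\rea\cM$ and $\sigma-1$ in $\ima\cM$. We get
\[
D_0\varphi_\sigma-c_0\ell_\sigma=R_1,\qquad D_0\ell_\sigma+2\nabla\log a_0\cdot\nabla\varphi_\sigma+\Delta\varphi_\sigma=R_2,
\]
where $R_1,R_2$ are analytic, homogeneous, and determined by the terms of smaller index. The first equation defines $\ell_\sigma$, and the second becomes the elliptic equation
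\[
D_0(c_0^{-1}D_0\varphi_\sigma)+\Delta\varphi_\sigma+2\nabla\log a_0\cdot\nabla\varphi_\sigma=R_2+D_0(c_0^{-1}R_1).
\]
For homogeneous functions, this is a linear second order ODE. We use the variable $y/\tau^\beta$ for $t<0$, and the variable $\tau/|y|^{1/\beta}$ near $t=0$. By ellipticity, the leading coefficient never vanishes. In case (S), there is thus no singular point, and we take any solution. In case (P), the only singular point is $r=0$. In the variable $s=r^2/\tau^{2\beta}$, the operator there has the form $4s(1+O(s))\partial_s^2+(2n+O(s))\partial_s+O(1)$ with analytic coefficients. Its exponents are $0$ and $1-\frac n2$, so the Frobenius method gives an analytic solution.

Let $\Psi$ be the sum of the series over $\sigma\leq L$, with $L$ large. Then $\cM(\Psi)$ obeys the estimates of $S^{L-2}$ for $|y|\leq\frac12$.

{\bf Step 2. Expansion at $t=0$.} Let $\varrho=r_0^2-|y|^2$. Choose a smooth radial $\chi$ with $0<\chi\leq1$ on $|y|<r_0$, such that $\chi=1$ for $|y|\leq r_0/2$ and $\chi=e^{-1/\varrho}$ near $|y|=r_0$. Add $\log\chi$ to $\Psi$. Let $\tilde S^\sigma$ be defined like $S^\sigma$, but on $|y|<r_0$ and with a negative power of $\varrho$ allowed in each estimate. Then $\cM(\Psi)\in\tilde S^{L-2}$.

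Suppose that $\cM(\Psi)=t^jR$ with $R\in\tilde S^\sigma$ and $\sigma\geq2$. Let $\chi_*\in C_c^\infty(\R)$ be equal to one near zero. We add to $\Psi$ the function
\[
\frac{i}{j+1}\,t^{j+1}R(0,y)\,\chi_*\Big(\frac{\tau}{|y|^{1/\beta}\varrho^M}\Big)\in t^{j+1}\tilde S^\sigma,
\]
where $M$ is so large that this function is bounded. By Taylor's formula, the new error belongs to $t^{j+1}\tilde S^{\sigma-2}$. After $m$ steps, $\cM(\Psi)\in t^m\tilde S^{L-2-2m}$.

Set $U=e^\Psi$ for $|y|<r_0$ and $U=0$ elsewhere. Near $|y|=r_0$, we have $|U|\approx e^{-1/\varrho}$, while the derivatives of $\Psi$ are bounded by powers of $1/\varrho$. This gives (b). Since $|\nabla^jU|\lesssim d^{-\alpha-j}$, properties (a) and (c) hold for $L$ large. Finally, $|U(0)|\leq C|y|^{-\alpha/\beta}$ with $C$ independent of $r_0$, and $2\alpha/\beta<n$ by \eqref{beta}.
\end{proof}

\section{Solvability of the linearized equation}\label{S3}

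This section contains the main estimate of the paper. For $|y|\leq r_0/2$, we have
\begin{equation}\label{expand}
\cN(U+e^{i\varphi}w)=\cN(U)+e^{i\varphi}\big(\cL w+\cQ(w)\big),
\end{equation}
where $\cQ(w)=\kappa\big(\Gamma(a+w)-\Gamma(a)-\Gamma'(a)w\big)$ and
\[
\cL w=iDw+\Delta w+c\rea w+V_1w,\qquad D=\partial_t+v\cdot\nabla+\tfrac12\dv v.
\]
The coefficients are $v=2\nabla\varphi$, $c=(p-1)\kappa a^{p-1}$, and $V_1=\rea(\cN(U)/U)-\Delta a/a$. By Proposition \ref{prop-app},
\begin{equation}\label{coef}
v-v_0\in S^{\beta-1+\sigma_0},\qquad c-c_0\in S^{2\beta-2+\sigma_0},\qquad V_1+\Delta a_0/a_0\in S^{-2\beta+\sigma_0}.
\end{equation}
The operator $\cL$ is real-linear, and it is symmetric for $\scal{\phi_1,\phi_2}=\rea\iint\phi_1\overline{\phi_2}\,dydt$. In this section and the next, $\|\cdot\|$ is the space-time $L^2$ norm.

For $0<\delta\leq r_0/24$, we set
\[
I=(-\delta,0),\qquad B_j=\{|y|<j\delta\},\qquad\Omega=I\times B_{12}.
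\]
Let $\chi_j\in C_c^\infty(B_{j+1})$ be radial, with values in $[0,1]$, and equal to one near $\{|y|\leq j\delta\}$. We fix
\[
1-\beta<s_0<s_1<1,
\]
and note that $\beta<\frac12<s_0$. Given $K_0$ and $m$, we define the following norms on $I\times\R^n$:
\[
\|w\|_X=\sum_{j\leq m}\|d^{-s_0(m-j)}\nabla^jw\|,\qquad\|F\|_Y=\sum_{j\leq m}\|d^{-K_0-s_1(m-j)}\nabla^jF\|.
\]
Elements of the space $Y$ are required to vanish for $y\notin B_8$.

\begin{proposition}[Right inverse]\label{prop-inv}
There exists $K_0=K_0(n,p,\beta)\geq1$ with the following property. Let $m\geq2$, and let $U$ be as in Proposition \ref{prop-app}. If $\delta$ is small enough, then there is a bounded real-linear operator $\cR:Y\to X$ such that $\cL\cR F=F$ in $I\times B_7$.
\end{proposition}

It is essential that $K_0$ does not depend on $m$. The proof uses the weights
\[
\mu=\mu(d)=d^{K_0}(1+\eta/d)^{-K_1},\qquad K_1\geq0,\quad0<\eta\leq1,
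\]
which satisfy $K_0\leq d\mu'(d)/\mu(d)\leq K_0+K_1$. All estimates below are uniform in $\eta$. For $\phi=f+ig$ with $f,g$ real, we set
\[
\|\phi\|_\mu^2:=\iint\mu^2\,e(\phi),\qquad e(\phi):=|\nabla\phi|^2+\lambda^2d^{-2}f^2+\lambda^{-2}|\phi|^2 .
\]

\subsection{A Lagrangian virial estimate}
In this subsection, $r$ stands for $|y|$ in case (P) and for $y$ in case (S). In case (S), $\Xi$ is extended as an odd function. We use the same letter for a vector field and for its component along $y/r$, and a subscript $r$ denotes $\partial_r$.

\begin{lemma}[Multiplier]\label{lem-mult}
For every $\eps_0>0$, there is $K_0=K_0(\eps_0,n,p,\beta)\geq1$ such that, for all $K_1$ and $\eta$, there is a smooth radial vector field $Z\in\mu^2S^\beta$ with $Z_r\in\mu^2S^0$, $Z_r\approx\mu^2$, and
\begin{equation}\label{mult}
|Z|\leq\eps_0\lambda Z_r,\qquad|\partial_tZ+v_0Z_r|\leq\eps_0\lambda d^{-1}Z_r .
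\end{equation}
The implicit constants may depend on $\eps_0$ and $K_1$.
\end{lemma}

\begin{proof}
Let $\beta'=\beta-2\alpha/n\in(0,1)$ be the degree of $\Xi$. Fix a smooth, even, positive function $\Theta$ which is constant near zero, nondecreasing on $[0,\infty)$, and equal to $|s|^{1/\beta'}$ for $|s|\geq1$. For small $\varsigma>0$, we put
\[
s=\frac{\Xi}{\varsigma\tau^{\beta'}},\qquad\rho=\varsigma^{1/\beta'}\tau\,\Theta(s),\qquad\Phi(\rho)=\rho^{2\alpha/n}\mu(\rho)^2,\qquad Z=\Xi\,\Phi(\rho).
\]
For $|s|\geq1$, we have $\rho=|\Xi|^{1/\beta'}$. Hence $\rho$ is smooth, positive, and homogeneous of degree one on $\Pi$. With $\Phi_1=\rho\Phi'/\Phi\in[2K_0,2K_0+2K_1+1]$, we compute from \eqref{label} that
\[
Z_r=\Xi_r\Phi\Big(1+\Phi_1\frac{s\Theta'(s)}{\Theta(s)}\Big),\qquad \partial_tZ+v_0Z_r=\frac{\Phi_1Z}{\tau}\Big(\beta'\frac{s\Theta'(s)}{\Theta(s)}-1\Big).
\]
The symbol bounds and $Z_r\approx\mu^2$ follow. In the rest of the proof, $C$ depends only on $n,p,\beta$. We have $|\Xi|\leq C|r|\Xi_r$ and $|r|\leq\lambda$.

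Where $|s|\geq1$, we get $\partial_tZ+v_0Z_r=0$ and $|Z|\leq CK_0^{-1}\lambda Z_r$. This fixes $K_0$. Where $|s|\leq1$, we have $|r|\leq C\varsigma\lambda$, and hence $d\leq2\tau$ for small $\varsigma$. There
\[
|Z|\leq C\varsigma\lambda Z_r,\qquad|\partial_tZ+v_0Z_r|\leq C(K_0+K_1)\varsigma\lambda d^{-1}Z_r.
\]
We conclude by taking $\varsigma$ small.
\end{proof}

\begin{lemma}[Virial estimate]\label{lem-vir}
There is $K_0=K_0(n,p,\beta)$ such that, for every $K_1$ and all small $\delta$,
\[
\|\phi\|_\mu\leq C\big(\|\mu\lambda\cL\phi\|+\|\mu\lambda^{-1}\phi\|\big),\qquad\phi\in C_c^\infty(\Omega),
\]
with $C$ independent of $\delta$ and $\eta$.
\end{lemma}

\begin{proof}
Let $Z$ be as in Lemma \ref{lem-mult}, and set $E=\partial_tZ+vZ_r-Zv_r\in\mu^2S^{\beta-1}$. By \eqref{coef} and homogeneity, for small $\delta$ we have in $\Omega$
\[
\sqrt c\approx\lambda/d,\qquad|c_r|\lesssim c/\lambda,\qquad|v_r|\lesssim1/d,\qquad|v-v_0|\leq\eps_0\lambda/d,
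\]
with constants depending only on $n,p,\beta$. By \eqref{mult}, we can therefore fix $\eps_0=\eps_0(n,p,\beta)$, and with it $K_0$, so that
\begin{equation}\label{small}
|Zc_r|\leq\tfrac14cZ_r,\qquad|E|\leq\tfrac12\sqrt c\,Z_r .
\end{equation}

The operator $\mathcal Z=Z\cdot\nabla+\frac12\dv Z$ is skew-symmetric, so $2\scal{\cL\phi,\mathcal Z\phi}=\scal{[\cL,\mathcal Z]\phi,\phi}$. We have $[D,\mathcal Z]=E\cdot\nabla+\frac12\dv E$. Since $\phi$ is radial or $n=1$, integration by parts gives
\begin{multline}\label{id1}
\iint\big(2Z_r|\nabla\phi|^2+Zc_rf^2+2Efg_r\big)\\
=-2\scal{\cL\phi,\mathcal Z\phi}+\iint\Big(\big(\tfrac12\Delta\dv Z-Z\partial_rV_1\big)|\phi|^2-(\dv E)fg\Big).
\end{multline}
Testing $\cL\phi$ against $Z_r\overline\phi$, we also get
\begin{multline}\label{id2}
\iint Z_r\big(cf^2+|\nabla g|^2-|\nabla f|^2\big)\\
=\scal{\cL\phi,Z_r\overline\phi}-\iint\Big(\big(\tfrac12\Delta Z_r+V_1Z_r\big)(f^2-g^2)+(\partial_tZ_r+v\cdot\nabla Z_r)fg\Big).
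\end{multline}
Note that the focusing term $cf^2$ has a favorable sign in \eqref{id2}. By \eqref{small}, we have $2|Efg_r|\leq Z_r(\frac14cf^2+g_r^2)$. The sum of the two left-hand sides is therefore at least
\[
\iint Z_r\big(|\nabla\phi|^2+\tfrac12cf^2\big).
\]
On the right-hand sides, the coefficients of $f^2$ and $g^2$ are $O(\mu^2\lambda^{-2})$, and those of $fg$ are $O(\mu^2d^{-1})$. Writing $d^{-1}|fg|=\lambda d^{-1}|f|\cdot\lambda^{-1}|g|$, we obtain $\|\phi\|_\mu^2\lesssim\big(\|\mu\lambda\cL\phi\|+\|\mu\lambda^{-1}\phi\|\big)\|\phi\|_\mu$.
\end{proof}

\subsection{Low frequencies}
Let $A_R=\{R\leq d\leq2R\}$ and $A_R'=\{R/2<d<4R\}$, viewed as subsets of $\R^{1+n}$.

\begin{lemma}\label{lem-low}
For every $\eps_1>0$, there are $R_0,C>0$ such that, for $R\leq R_0$ and $\phi\in C_c^\infty(\{t<0\})$,
\[
\iint_{A_R}\lambda^{-2}|\phi|^2\leq\eps_1\iint_{A_R'}e(\phi)+C\iint_{A_R'}\lambda^2|\cL\phi|^2.
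\]
\end{lemma}

\begin{proof}
Suppose that the estimate fails along sequences $R_j\to0$ and $C_j\to\infty$. Replace $(t,y)$ by $(R_jt,R_j^\beta y)$, and let $h_j=R_j^{1-2\beta}\to0$. The operator $R_j^{2\beta}\cL$ becomes
\[
\cL_j=ih_j^{-1}D_j+\Delta+h_j^{-2}c_j\rea+V_{1,j}.
\]
By \eqref{coef}, the coefficients $v_j,c_j,V_{1,j}$ converge with all derivatives to $v_0,c_0,-\Delta a_0/a_0$, uniformly on $A_1'\cap\Pi$. After normalization, we have functions $\phi_j=h_jf_j+ig_j$, vanishing near $\{t\geq0\}$, such that
\[
\|\phi_j\|_{L^2(A_1)}=1,\qquad\|(\phi_j,\nabla\phi_j,f_j)\|_{L^2(A_1')}\lesssim1,\qquad\|\cL_j\phi_j\|_{L^2(A_1')}\to0.
\]
The imaginary part of $\cL_j\phi_j$, and $h_j$ times its real part, give
\[
D_jf_j+(\Delta+V_{1,j})g_j\to0,\qquad D_jg_j-c_jf_j-h_j(\Delta+V_{1,j})\rea\phi_j\to0
\]
in $L^2(A_1')$. Hence, locally in $A_1'$, the sequence $g_j$ is bounded in $L^2_tH^1_y$, and $\partial_tg_j$ is bounded in $L^2_tH^{-1}_y$. By the Aubin--Lions lemma, along a subsequence, $g_j\to g$ in $L^2_{\rm loc}(A_1')$ and $f_j\rightharpoonup f$. In particular, $\|g\|_{L^2(A_1)}=1$.

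Let $D_\infty=D_0+\frac12\dv v_0$. In the limit, we get $D_\infty g=c_0f$ and
\[
D_\infty(c_0^{-1}D_\infty g)+\Delta g-\frac{\Delta a_0}{a_0}g=0.
\]
These equations hold in the connected open set $A_1'\cap\Pi'$, including across $t=0$, because each $\phi_j$ vanishes near $\{t\geq0\}$. The last equation is elliptic with analytic coefficients, so $g$ is analytic there. Since $g=0$ for $t>0$, we get $g\equiv0$, a contradiction.
\end{proof}

We multiply the estimate of Lemma \ref{lem-low} by $\mu(R)^2$ and sum over dyadic $R$. Taking first $\eps_1$ and then $\delta$ small, we absorb the last term in Lemma \ref{lem-vir}. This proves the following.

\begin{corollary}\label{cor-apriori}
For every $K_1$, if $\delta$ is small enough, then $\|\phi\|_\mu\lesssim\|\mu\lambda\cL\phi\|$ for all $\phi\in C_c^\infty(\Omega)$, uniformly in $\eta$.
\end{corollary}

\subsection{Proof of Proposition \ref{prop-inv}}
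Duality gives only $L^2$ solutions, so we gain regularity one frequency at a time. Let $\vartheta$ be smooth, with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. We write $\vartheta_R=\vartheta(d/R)$. For large $\Lambda$, we set
\[
\eta=\Lambda^{-1/s_1},\qquad\eta'=\Lambda^{-1/s_0}\ll\eta,\qquad[F]_{\Lambda,l}=\sum_{j\leq l}\Lambda^{-j}\|d^{-K_0}\nabla^jF\|.
\]
Both $\Lambda(\eta')^{\beta}$ and $\Lambda(\eta')^{1-\beta}$ are positive powers of $\Lambda$.

\begin{lemma}\label{lem-freq}
If $\delta$ is small enough, then the following holds for all large $\Lambda$. Let $F$ be supported in $\{d\geq\eta/2,\ y\in B_9\}$. Then there is $w$, depending real-linearly on $F$ and supported in $\{d\geq\eta',\ y\in B_9\}$, such that
\[
[w]_{\Lambda,m+1}\lesssim[F]_{\Lambda,2m},\qquad\|\chi_7(\cL w-F)\|_Y\lesssim\Lambda^{-1}[F]_{\Lambda,2m}.
\]
\end{lemma}

\begin{proof}
Assume that $[F]_{\Lambda,2m}=1$. The number $K_1$ will be chosen at the end in terms of $m,K_0,s_0,s_1$, and $\delta$ is then given by Corollary \ref{cor-apriori}. Let $\bar d=d+\eta'$, $\bar\lambda=\bar d^\beta$, and $\bar\mu=\mu(\bar d)$.

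{\bf Step 1. Duality.} For a distribution $H$ on $I\times\R^n$, we define
\[
\|H\|_*=\inf\Big\{\Big\|\frac{\bar\lambda H_0}{\bar\mu}\Big\|+\Big\|\frac{H_1}{\bar\mu}\Big\|+\Big\|\frac{\bar dH_2}{\bar\lambda\bar\mu}\Big\|\ :\ H=H_0+\dv H_1+H_2,\ H_2\text{ real}\Big\}.
\]
On $O=(I\times B_{11})\cap\{d>2\eta'\}$, the weights with and without bars are comparable. Hence, by Corollary \ref{cor-apriori},
\[
|\scal{H,\phi}|\lesssim\|H\|_*\|\phi\|_\mu\lesssim\|H\|_*\|\bar\mu\bar\lambda\cL\phi\|,\qquad\phi\in C_c^\infty(O).
\]
We apply the Riesz theorem in the closure of the space of all $\bar\mu\bar\lambda\cL\phi$. It yields a real-linear operator $\cR_O$ such that $\cL\cR_OH=H$ in $O$ and $\|\cR_OH/(\bar\mu\bar\lambda)\|_{L^2(O)}\lesssim\|H\|_*$. In case (P), radial test functions suffice, since $H$ and $\cR_OH$ are radial.

{\bf Step 2. Conjugation.} Let $\cB=(1-\Lambda^{-2}\Delta)^m$. For $j\leq2m-1$, the operator $T_j=\Lambda^{-j}\nabla^j\cB^{-1}$ is convolution with an integrable, exponentially decaying kernel at scale $\Lambda^{-1}$. Since $\bar\lambda$ is Lipschitz in $y$ and $\bar\lambda\geq\Lambda^{-1}$, we have
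\[
(\bar\mu\bar\lambda)(t,y)\lesssim(1+\Lambda|y-y'|)^C(\bar\mu\bar\lambda)(t,y').
\]
So the $T_j$ are uniformly bounded for the norm $\|z/(\bar\mu\bar\lambda)\|$.

Let $\cL'$ be obtained from $\cL$ by multiplying $v,c,V_1$ by $\chi_{11}\vartheta_{\eta'}$, so that $\cL'=\cL$ in $O$. Keeping the same letters for the new coefficients, we have
\[
\cC:=[\cB,\cL']\cB^{-1}=\Big([\cB,V_1-\tfrac i2\dv v]+i\dv[\cB,v]+[\cB,c]\rea\Big)\cB^{-1}.
\]
If $\mathsf a\in S^\sigma$ is supported in $d\geq\eta'$, then the Leibniz rule gives
\[
|[\cB,\mathsf a]\cB^{-1}z|\lesssim\frac{d^\sigma}{\Lambda\lambda}\sum_{j\leq2m-1}|T_jz|.
\]
We use this with $\sigma=-1$, $\beta-1$, and $2\beta-2$, and we take the three terms of $\cC z$ as $H_0$, $\dv H_1$, and $H_2$. Each of them produces the factor $\lambda/(d\Lambda)$. Therefore
\[
\|\cC z\|_*\lesssim\Lambda^{-1}(\eta')^{\beta-1}\|z/(\bar\mu\bar\lambda)\|,
\]
and the prefactor tends to zero as $\Lambda\to\infty$. Moreover, $\|\cB F\|_*\lesssim1$, because $\bar\mu\approx d^{K_0}$ on the support of $F$. Let $\tilde\chi=\chi_{10}\vartheta_{4\eta'}$. For large $\Lambda$, a Neumann series solves
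\[
z=\tilde\chi\,\cR_OH,\qquad H=\cB F-\cC z,
\]
with $\|z/(\bar\mu\bar\lambda)\|\lesssim1$. We define
\[
w'=\cB^{-1}z,\qquad w=\chi_8\vartheta_{16\eta'}w'.
\]
Since $m+1\leq2m-1$, the bounds on $T_j$ give $[w]_{\Lambda,m+1}\lesssim1$.

{\bf Step 3. The error.} We have
\begin{equation}\label{err}
\chi_7(\cL w-F)=\chi_7\vartheta_{16\eta'}(\cL'w'-F)+\chi_7[\cL,\vartheta_{16\eta'}]w',
\end{equation}
and
\[
\cB(\cL'w'-F)=\cL'z-H=(\tilde\chi-1)H+[\cL,\tilde\chi]\cR_OH.
\]
The last expression is bounded in $L^2(I,H^{-1})$ by a power of $\Lambda$, and it vanishes on $\{d>8\eta',\ y\in B_{10}\}$. At each time, its support is thus at distance $\gtrsim(\eta')^\beta$ from that of $\chi_7\vartheta_{16\eta'}$. The kernel of $\cB^{-1}$ and its derivatives decay exponentially at scale $\Lambda^{-1}$. So the first term in \eqref{err} is $O(\Lambda^{-M})$ in $Y$ for every $M$.

The second term is supported where $d\approx\eta'$, and there $\bar\mu\lesssim(\eta'/\eta)^{K_1}$. Its $Y$ norm involves at most $m+1$ derivatives of $w'$. It is therefore $\lesssim\Lambda^{C}(\eta'/\eta)^{K_1}$, where the exponent $C$ depends only on $m$ and $K_0$. We choose $K_1$ such that $K_1(s_0^{-1}-s_1^{-1})\geq C+1$.
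\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-inv}]
Let $\|F\|_Y=1$ and $\tilde F=d^{-K_0}F$. Then $\|\tilde F\|_{L^2H^m}+\|d^{-s_1m}\tilde F\|\lesssim1$. Let $M_\Lambda$ be convolution in $y$, at scale $\Lambda^{-1}$, with a radial $C_c^\infty$ function of integral one whose moments of orders $1,\dots,m$ vanish. For dyadic $\Lambda\geq\Lambda_0$, we set
\[
S_\Lambda=M_\Lambda(\vartheta_{\eta}\tilde F),\qquad F_{\Lambda_0}=d^{K_0}S_{\Lambda_0},\qquad F_\Lambda=d^{K_0}(S_\Lambda-S_{\Lambda/2})\quad(\Lambda>\Lambda_0).
\]
Then $F=\sum F_\Lambda$ in $L^2$, and for large $\Lambda_0$ each $F_\Lambda$ has the support required in Lemma \ref{lem-freq}. The weighted bound on $\tilde F$ and Plancherel's theorem give
\[
\sum_\Lambda\Lambda^{2m}\|(1-\vartheta_\eta)\tilde F\|^2\lesssim1,\qquad\sum_\Lambda\Lambda^{2m-2j}\|\nabla^j(M_\Lambda-M_{\Lambda/2})\tilde F\|^2\lesssim_j1.
\]
Consequently, uniformly in $\Lambda_0$,
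\[
[F_{\Lambda_0}]_{\Lambda_0,2m}\lesssim1,\qquad\sum_{\Lambda>\Lambda_0}\Lambda^{2m}[F_\Lambda]_{\Lambda,2m}^2\lesssim1.
\]

Let $w_\Lambda$ be given by Lemma \ref{lem-freq}, and set $\cR_0F=\sum w_\Lambda$. For $j\leq m+1$, we have $\|d^{-K_0}\nabla^jw_\Lambda\|\leq e_\Lambda\Lambda^{j-m}$, where $\sum e_\Lambda^2\leq C(\Lambda_0)$. For $j<m$, we have $d^{-s_0(m-j)}\lesssim d^{-K_0}\Lambda^{m-j-1}$ on the support of $w_\Lambda$. The corresponding terms of the $X$ norm are thus $O(e_\Lambda/\Lambda)$, which is summable. For $j=m$, one integration by parts gives
\[
|\scal{\nabla^mw_\Lambda,\nabla^mw_{\Lambda'}}|\lesssim e_\Lambda e_{\Lambda'}\Lambda/\Lambda'\qquad(\Lambda\leq\Lambda'),
\]
and Schur's test applies. Hence $\cR_0:Y\to X$ is bounded.

The operator $\cE_0F=\chi_7(\cL\cR_0F-F)$ has norm $O(\Lambda_0^{-1})$ on $Y$. We fix $\Lambda_0$ large and set $\cR=\cR_0(1+\cE_0)^{-1}$.
\end{proof}

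\section{The nonlinear problem near the singularity}\label{S4}

In this section, we solve the nonlinear equation with a prescribed forcing near $y=0$, up to an error which vanishes to high order at $t=0$. From now on, $k=1$ for Theorems \ref{theo-point} and \ref{theo-sphere}, and $k$ is the given integer for Theorem \ref{theo-odd}.

\begin{proposition}\label{prop-forced}
Let $m$ be large in terms of $n,p,\beta,k,s_0,s_1$, and let $\delta$ be as in Proposition \ref{prop-inv}. For every sufficiently small $G\in Y$ vanishing for $y\notin B_2$, there is a function $U_G$ such that
\[
\cN(U_G)=e^{i\varphi}G+\cE_G\quad\text{in }I\times\R^n,\qquad\|\cE_G(t)\|_{H^k}\lesssim\tau^{m-k-5}.
\]
The difference $U_G-U$ belongs to $C(\bar I,H^{m-3}_{\rm loc}(\R^n\setminus\{0\}))$, vanishes for $y\notin B_8$, and satisfies
\begin{equation}\label{close}
|\nabla^j(U_G-U)|\lesssim d^{m/2}\|G\|_Y,\qquad j\leq k+1.
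\end{equation}
The maps $G\mapsto U_G-U$ and $G\mapsto\cE_G$ are continuous from $Y$ to $L^\infty(I\times\R^n)$.
\end{proposition}

\begin{proof}
{\bf Step 1. An exact local solution.} Let $F\in Y$ and $w=\cR F$. Since $s_0>1-\beta$, the equation $\cL w=F$ gives
\[
\sum_{j\leq m-2}\big\|\partial_t\big(d^{-s_0(m-2-j)}\nabla^jw\big)\big\|_{L^2(I\times B_7)}\lesssim\|F\|_Y.
\]
Hence the functions $d^{-s_0(m-2-j)}\nabla^jw$ are bounded in $C(\bar I,L^2(B_7))$. By the embedding $H^n(B_7)\subset L^\infty(B_7)$,
\begin{equation}\label{ptw}
|\nabla^jw|\lesssim d^{s_0(m-j-n-2)}\|F\|_Y\quad\text{in }I\times B_7,\qquad j\leq m-n-2.
\end{equation}

We have $\cQ(w)=\kappa a^pq(w/a)$, where $q$ is smooth near zero and vanishes there to second order. Also $a\gtrsim1$ and $a^{p-1}\lesssim d^{-2}$. So for small $F$ and $j\leq m$, the function $|\nabla^j\cQ(w)|$ is bounded by a finite sum of terms
\[
Cd^{-2-\beta j_0}|\nabla^{j_1}w|\cdots|\nabla^{j_l}w|,\qquad l\geq2,\quad j_0+\dots+j_l=j,\quad j_1\geq\dots\geq j_l.
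\]
As $j_2\leq m/2$, we may apply \eqref{ptw} to all factors but the first. Each term is then at most
\[
Cd^{s_0(m-j)+s_0(m-n-2)-2}\,\|F\|_Y\,d^{-s_0(m-j_1)}|\nabla^{j_1}w|.
\]
Since $2s_0>s_1$, we may assume that $(2s_0-s_1)m\geq K_0+n+4$. Then $\|\chi_6\cQ(\cR F)\|_Y\lesssim\|F\|_Y^2$. The same computation for differences shows that $F\mapsto\chi_6\cQ(\cR F)$ has Lipschitz constant $O(R)$ on the ball of radius $R\ll1$ in $Y$. By the contraction principle, the equation
\[
F=G-\chi_6\cQ(\cR F)
\]
has a unique small solution, which is Lipschitz in $G$ and vanishes for $G=0$. The function $w=\cR F$ satisfies $\cL w+\cQ(w)=G$ in $I\times B_6$.

{\bf Step 2. Gluing.} Let $U_1=U+e^{i\varphi}\chi_5w$. By \eqref{expand}, we have $\cN(U_1)=\cN(U)+e^{i\varphi}G+E_1$, where
\[
E_1=e^{i\varphi}\big([\cL,\chi_5]w+\cQ(\chi_5w)-\chi_5\cQ(w)\big).
\]
This error is supported in $B_6\setminus B_5$, and it is $O(\|G\|_Y)$ in $C(\bar I,H^{m-3})$. Consider the backward Cauchy problem
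\[
i\partial_t\psi+\Delta\psi+(\chi_8-\chi_2)\big(-V\psi+\kappa\Gamma(U_1+\psi)-\kappa\Gamma(U_1)\big)=-E_1,\qquad\psi(0)=0.
\]
On $B_9\setminus B_2$, the function $U_1$ is bounded in $H^{m-3}$ and bounded away from zero. The nonlinearity is therefore Lipschitz on a small ball of $H^{m-3}(\R^n)$, and it vanishes at $\psi=0$. For small $G$, we get a solution $\psi\in C(\bar I,H^{m-3})$ of size $O(\|G\|_Y)$, depending continuously on $G$.

We claim that $\psi$ vanishes to high order at $t=0$ away from the support of $E_1$. Let $s=m-3$. Let $\chi,\chi'$ be cutoff functions vanishing near $\overline{B_6}\setminus B_5$, with $\chi'=1$ near the support of $\chi$. The $L^2$ estimate and interpolation give
\[
\Big|\frac d{dt}\|\chi\psi\|_{L^2_y}\Big|\lesssim\|\chi'\psi\|_{H^1_y}\lesssim\|\chi'\psi\|_{L^2_y}^{1-1/s}.
\]
Thus, if $\|\chi\psi\|_{L^2_y}=O(\tau^\sigma)$ for all such $\chi$, then the same holds with $\sigma$ replaced by $1+\sigma(1-1/s)$. Starting from $\sigma=0$, these exponents converge to $s$. After finitely many steps, $\|\chi\psi\|_{L^2_y}\lesssim\tau^{s-1}$. By interpolation,
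\begin{equation}\label{flat}
\|\chi\psi(t)\|_{H^{k+1}}\lesssim\tau^{s-k-2}=\tau^{m-k-5}.
\end{equation}

Let $\hat\chi=\chi_7-\chi_3$ and $U_G=U_1+\hat\chi\psi$. Then
\[
\cE_G=\cN(U)+[\Delta,\hat\chi]\psi+\kappa\big(\Gamma(U_1+\hat\chi\psi)-\Gamma(U_1)\big)-\kappa\hat\chi\big(\Gamma(U_1+\psi)-\Gamma(U_1)\big).
\]
The function $\cE_G-\cN(U)$ is supported in $(B_4\setminus B_3)\cup(B_8\setminus B_7)$. The bound on $\cE_G$ thus follows from \eqref{flat} and Proposition \ref{prop-app}(c). Finally, \eqref{close} follows from \eqref{ptw} for large $m$, because $s_0>\frac12$.
\end{proof}

\section{Blow-up solutions}\label{S5}

In this section, we remove the error $\cE_G$ and prove Theorems \ref{theo-point}, \ref{theo-sphere}, and \ref{theo-odd}. We return to $\R^N$, regard functions of $y$ as radial functions of $x$, and set $u_G=JU_G$. Now $\scal{\cdot,\cdot}$ and $\|\cdot\|$ refer to $L^2(\R^N)$ with its real inner product. We work on $[-T,0)$, where $T\leq\delta$ is chosen last.

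\emph{The letter $C_*$ denotes constants which depend only on $N,b,p,\beta,k$, and in particular not on $m$.} It may increase from line to line. The constants implicit in $\lesssim$ may depend on $m,U,\delta$, but not on $t,T,G$.

\subsection{A stabilized linear equation}
Let $\tilde\varphi=\chi_0\varphi$, $\tilde v=2\nabla\tilde\varphi$, $\tilde c=\chi_0c$, and $\tilde D=\partial_t+\tilde v\cdot\nabla+\frac12\dv\tilde v$. By \eqref{coef}, the leading behavior of these coefficients as $\tau\to0$ is given by the Euler profile. So there is $\omega_0=\omega_0(N,p,\beta)$ such that, with $\omega=\omega_0\tau^{\beta-1}$ and for small $T$,
\begin{equation}\label{struct}
0\leq\tilde c\leq\tfrac14\omega^2,\qquad|\nabla^j\tilde v|\leq C_*\tau^{\beta-1-j\beta}\ \ (j\leq k+2),\qquad|(\partial_t+\tilde v\cdot\nabla)\tilde c|\leq C_*\tau^{-1}\omega^2.
\end{equation}
We introduce the operators
\[
\cP=\omega^2\chi_1e^{\Delta/\omega^2}\chi_1,\qquad L_Gz=i\partial_tz+\Delta z+|x|^b\Gamma'(u_G)z-e^{i\tilde\varphi}\cP(e^{-i\tilde\varphi}z).
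\]

For Theorem \ref{theo-odd}, let $\cX_\tau=L^\infty H^k$ and $\cY_\tau=L^1H^k$ on the time interval $(-\tau,0)$. For the other two theorems, let
\[
\cX_\tau=L^\infty H^1\cap L^{q_1}W^{1,q_2},\qquad\cY_\tau=L^1H^1+L^{q_1'}W^{1,q_2'}
\]
on the same interval. Here $(q_1,q_2)$ is the admissible pair $\big(\frac{2N}{N-2},\frac{2N^2}{N^2-2N+4}\big)$ used in \cite{DMS} if $N\geq3$, and $q_1=q_2=2+\frac4N$ if $N\leq2$. By Strichartz estimates \cite{Caz}, the free Duhamel operator from $t=0$ is bounded from $\cY_\tau$ to $\cX_\tau$.

\begin{lemma}\label{lem-lin}
There is $C_*$ such that the following holds for small $T$. Let $K\geq2C_*$, and let $\|H\|_{\cY_\tau}\leq\tau^K$ for all $\tau\leq T$. Then $L_Gz=H$ has a solution $z\in C([-T,0),H^k)$ with $\|z\|_{\cX_\tau}\lesssim\tau^{K-C_*}$. It is the only solution with $\|z(t)\|_{H^1}=O(\tau^{C_*})$.
\end{lemma}

\begin{proof}
We have $L_G=i\partial_t+\Delta+\mathcal V(t)$, where $\mathcal V(t)$ has norm $\lesssim\tau^{-C_*}$ on $H^j$ for $j\leq k+1$. The Cauchy problem is therefore well-posed in these spaces for $t<0$, and the computations below are justified by density.

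Let $z=e^{i\tilde\varphi}\zeta$ and $\tilde H=e^{-i\tilde\varphi}H$. The equation becomes
\begin{equation}\label{zeta}
i\tilde D\zeta=\cS\zeta-\cW\zeta+\tilde H,\qquad\cS=-\Delta-\tilde c\rea+\cP,
\end{equation}
where $\cW$ is a real-linear multiplication operator. Where $\chi_0=1$, we have
\[
\cW=V+V_1+\kappa\big(\Gamma'(e^{-i\varphi}U_G)-\Gamma'(a)\big).
\]
By Proposition \ref{prop-app} and \eqref{close}, $|\nabla^j\cW|\lesssim\tau^{-(2+j)\beta}$ on $\R^N$ for $j\leq k+1$. Define
\[
\cH(\zeta)=\scal{\cS\zeta,\zeta}+\tau^{-1}\|\zeta\|^2,\qquad\tn\zeta^2=\|\nabla\zeta\|^2+\omega^2\|\chi_1\zeta\|^2+\tau^{-1}\|\zeta\|^2.
\]
The inequality $1\leq s+e^{-s}$ and Plancherel's theorem give $\omega^2\|\chi_1\zeta\|^2\leq\|\nabla(\chi_1\zeta)\|^2+\scal{\cP\zeta,\zeta}$. Since $\tilde c\leq\frac14\omega^2\chi_1^2$, it follows for small $T$ that
\[
\tfrac16\tn\zeta^2\leq\cH(\zeta)\leq\tn\zeta^2.
\]
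Let $\cH(\cdot,\cdot)$ be the associated bilinear form. From \eqref{zeta}, we get
\[
\frac d{dt}\cH(\zeta)=\scal{[\tilde D,\cS]\zeta,\zeta}+\tau^{-2}\|\zeta\|^2+2\tau^{-1}\scal{i\tilde c\rea\zeta,\zeta}+2\cH(\zeta,i\cW\zeta-i\tilde H).
\]
We estimate the commutator using \eqref{struct} and $\beta<\frac12$. First,
\[
|\scal{[\tilde D,\Delta]\zeta,\zeta}|\leq C_*\big(\|\nabla\tilde v\|_{L^\infty}\|\nabla\zeta\|^2+\|\nabla^3\tilde v\|_{L^\infty}\|\zeta\|^2\big)\leq C_*\tau^{-1}\tn\zeta^2.
\]
Next, $\tilde D$ commutes with $\chi_1$, because $\chi_1=1$ on the support of $\tilde v$. By Friedrichs' commutator lemma, $[\tilde D,\omega^2e^{\Delta/\omega^2}]$ has norm at most $C_*\tau^{-1}\omega^2$ on $L^2$. Hence $\cP$ and $\tilde c$ contribute at most $C_*\tau^{-1}\omega^2\|\chi_1\zeta\|^2$. We also have $\tn{\cW\zeta}\leq\tau^{-1}\tn\zeta$ for small $T$. Altogether,
\begin{equation}\label{gron}
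\Big|\frac d{dt}\cH(\zeta)^{1/2}\Big|\leq C_*\tau^{-1}\cH(\zeta)^{1/2}+C_*\tn{\tilde H}.
\end{equation}
This proves uniqueness.

Suppose now that $\|H(t)\|_{H^k}\leq\tau^K$. We solve backward from zero data at $t=-\eps$. For $K$ above a constant $C_*$, Gronwall's inequality gives $\|z(t)\|_{H^1}\lesssim\tau^{K-C_*}$, uniformly in $\eps$. For $1\leq j\leq k-1$, we apply $\nabla^j$ to \eqref{zeta}. The commutator terms with $j$ derivatives of $\zeta$ have the form $\nabla\tilde v\,\nabla^j\zeta$, and their norm $\tn\cdot$ is at most $C_*\tau^{-1}\tn{\nabla^j\zeta}$. The other commutator terms have norm $\lesssim\tau^{-C_*}\|\zeta\|_{H^j}$. By \eqref{gron} and induction on $j$, we get $\|z(t)\|_{H^k}\lesssim\tau^{K-C_*}$. We then take a weak limit as $\eps\to0$.

For general $H$, let $z_0$ be the free Duhamel solution vanishing at $t=0$. We apply the previous case to $L_G(z-z_0)=-\mathcal Vz_0$. The $\cX_\tau$ norm of $z$ is recovered from $(i\partial_t+\Delta)z=H-\mathcal Vz$.
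\end{proof}

\subsection{Nonlinear estimates}
Let $\theta=\frac12\min\{1,p-1\}$ and
\[
\cQ_G(z)=|x|^b\big(\Gamma(u_G+z)-\Gamma(u_G)-\Gamma'(u_G)z\big).
\]

\begin{lemma}\label{lem-non}
Let $K\geq C_*$, and let $z$ be radial with $\|z\|_{\cX_\tau}\leq\tau^K$ for all $\tau\leq T$. Then
\[
\|\cQ_G(z)\|_{\cY_\tau}+\|\cQ_G(z)\|_{L^\infty((-\tau,0),H^{-1})}\lesssim\tau^{(1+\theta)K-C_*}.
\]
\end{lemma}

\begin{proof}
It suffices to work on each interval $(-\tau,-\tau/2)$ and to sum. In the setting of Theorem \ref{theo-odd}, $\Gamma$ is a polynomial, $H^k$ is an algebra, and $\|u_G\|_{H^k}\lesssim\tau^{-C_*}$. The result follows in this case.

In the other cases, let $R(\mathsf u,z)=\Gamma(\mathsf u+z)-\Gamma(\mathsf u)-\Gamma'(\mathsf u)z$. Using Taylor's formula if $|z|\leq|\mathsf u|/2$, and estimating term by term otherwise, we find
\begin{align*}
|z|^{-1}|R|+|\partial_zR|&\lesssim|\mathsf u|^{p-1-\theta}|z|^\theta+|z|^{p-1},\\
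|\mathsf u|^{1-\theta}|\partial_{\mathsf u}R|&\lesssim|\mathsf u|^{p-1-2\theta}|z|^{1+\theta}+|z|^{p-\theta}.
\end{align*}
We have $|u_G|\lesssim\tau^{-C_*}$ and $|\nabla u_G|\lesssim\tau^{-C_*}|u_G|^{1-\theta}$ by Proposition \ref{prop-app} and \eqref{close}. Also, if $b>0$, then $|x|\approx1$ on the support of $u_G$. Hence
\begin{equation}\label{Qpt}
|\cQ_G(z)|+|\nabla\cQ_G(z)|\lesssim\tau^{-C_*}\big(|z|^\theta\mathbf 1_{|x|\leq2}+|x|^b|z|^{p-1}\big)h,\qquad h:=|z|+|\nabla z|+b\frac{|z|}{|x|}.
\end{equation}
For $\cQ_G(z)$ itself, the same bound holds with $|z|$ in place of $h$. The two terms on the right are homogeneous in $z$, of degrees $1+\theta$ and $p\geq1+\theta$. It is therefore enough to bound them when $\|z\|_{\cX_\tau}=1$. We split $\cQ_G(z)$ with a smooth cutoff into parts supported in $|x|\geq1$ and in $|x|\leq2$.

$\bullet$ For $|x|\geq1$, the radial Sobolev inequality $|z|\lesssim|x|^{-\frac{N-1}2}$ and the condition $2b\leq(N-1)(p-1)$ show that the bracket in \eqref{Qpt} is bounded. The product is then bounded in $L^\infty L^2$.

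$\bullet$ For $|x|\leq2$ and $N\geq3$, we use $|z|\lesssim|x|^{-\frac{N-2}2}$ and $p-1\leq\frac{4+2b}{N-2}$. The bracket is $\lesssim1+|z|^{\frac4{N-2}}$. Since $q_2<N$, the H\"older, Sobolev, and Hardy inequalities give
\[
\|h\|_{L^\infty L^2}\lesssim1,\qquad\big\||z|^{\frac4{N-2}}h\big\|_{L^{q_1'}L^{q_2'}}\lesssim\|\nabla z\|_{L^{q_1}L^{q_2}}^{\frac4{N-2}}\|h\|_{L^{q_1}L^{q_2}}\lesssim1.
\]

$\bullet$ For $|x|\leq2$ and $N\leq2$, the bracket is bounded in $L^\infty L^s$ for all $s<\infty$, and $h$ is bounded in $L^\infty L^s$ for all $s<2$. The product is thus bounded in $L^\infty L^{q_2'}$.

The $H^{-1}$ estimate follows from the same bounds on the bracket and the dual Sobolev embedding.
\end{proof}

\subsection{Proof of Theorems \ref{theo-point}, \ref{theo-sphere}, and \ref{theo-odd}}
We set
\[
K=s_1m+K_0+3.
\]
Recall that $s_1<1$, and that $K_0$ and $C_*$ do not depend on $m$. We can therefore fix $m$ so large that Proposition \ref{prop-forced} applies and
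\begin{equation}\label{choice}
K\geq2C_*,\qquad\min\{m-k-5,\ (1+\theta)K-C_*\}\geq K+C_*+1,
\end{equation}
where $C_*$ is the largest of the constants above. This determines $U$ and then $\delta$.

{\bf Step 1. The fixed point.} Let $\cK$ be the set of radial functions $z$ such that
\[
\|z\|_{\cX_\tau}\leq\tau^K\quad\text{for all }\tau\leq T,\qquad\|\partial_tz\|_{L^\infty((-T,0),H^{-1})}\leq1.
\]
By the Rellich and Arzel\`a--Ascoli theorems, $\cK$ is a compact convex subset of $C([-T,0],L^2_{\rm loc}(\R^N))$. For $z\in\cK$, we define
\[
G=G(z)=-J^{-1}e^{i(\tilde\varphi-\varphi)}\cP(e^{-i\tilde\varphi}z)\quad\text{for }t>-T,\qquad G=0\quad\text{for }t\leq-T.
\]
This is a function of $(t,y)$ which vanishes for $y\notin B_2$. By the smoothing property of the heat kernel,
\[
\|\nabla^jG(t)\|_{L^2}\lesssim\omega^{2+j}\|\chi_1z(t)\|\lesssim\tau^{-2-s_1j}\|\chi_1z(t)\|.
\]
Since $d\geq\tau$, it follows that
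\[
\|G(z)\|_Y\lesssim\sup_t\tau^{1-K}\|\chi_1z(t)\|\leq T.
\]
So $G(z)$ is small in $Y$ for small $T$. Applying this estimate to differences, we also see that $z\mapsto G(z)$ is continuous from $\cK$ to $Y$.

Let $\cT(z)$ be the solution $z'$, given by Lemma \ref{lem-lin}, of
\[
L_Gz'=-J\cE_G-\cQ_G(z),\qquad G=G(z).
\]
It is radial by uniqueness. By Proposition \ref{prop-forced}, Lemmas \ref{lem-lin} and \ref{lem-non}, and \eqref{choice}, we have $\|z'\|_{\cX_\tau}\lesssim\tau^{K+1}$. The equation then gives $\|\partial_tz'\|_{H^{-1}}\lesssim\tau$. Thus $\cT(\cK)\subset\cK$ for small $T$.

To see that $\cT$ is continuous, let $z_j\to z$ in $\cK$ and $G_j=G(z_j)$. By Proposition \ref{prop-forced}, $u_{G_j}-u_G$ and $\cE_{G_j}-\cE_G$ tend to zero uniformly. Along a subsequence, $\cQ_{G_j}(z_j)\to\cQ_G(z)$ almost everywhere. This sequence is bounded in $L^s_{\rm loc}$ for some $s>1$, by the proof of Lemma \ref{lem-non}, so it converges in the sense of distributions. Every limit point of $\cT(z_j)$ in $\cK$ therefore solves the equation defining $\cT(z)$. By uniqueness, it equals $\cT(z)$.

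The Schauder--Tychonoff theorem now gives $z\in\cK$ with $\cT(z)=z$. Let $u=u_G+z$. By \eqref{reduc} and the definition of $G$,
\[
i\partial_tu+\Delta u+|x|^b\Gamma(u)=Je^{i\varphi}G+J\cE_G+L_Gz+e^{i\tilde\varphi}\cP(e^{-i\tilde\varphi}z)+\cQ_G(z)=0.
\]
Thus $u\in C([-T,0),H^k)$ is a radial solution to \eqref{NLS}. In Theorems \ref{theo-point} and \ref{theo-sphere}, it also belongs to $L^{q_1}_{\rm loc}([-T,0),W^{1,q_2})$, so it is the solution given by the local theory.

{\bf Step 2. Asymptotics.} By Proposition \ref{prop-forced}, $u-JU$ belongs to $C([-T,0],H^k)$. By Proposition \ref{prop-app}, we have $|\nabla U|\lesssim d^{\beta-1-\alpha}$ and, for each $\xi\in\R^n$,
\[
\tau^{\alpha+1-\beta}|\nabla U|(-\tau,\tau^\beta\xi)\to(a_0|\nabla\varphi_0|)(-1,\xi)\qquad\text{as }\tau\to0.
\]
Here the term $\nabla a=O(d^{-\alpha-\beta})$ is of lower order, since $\beta<\frac12$. By \eqref{gamma}, we have $\gamma=\alpha+1-\beta-\frac{n\beta}2$. The condition $\gamma>0$ says precisely that $d(-1,\cdot)^{\beta-1-\alpha}\in L^2(\R^n)$. In that case, dominated convergence gives
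\[
\tau^\gamma\|\nabla U(t)\|_{L^2(\R^n)}\to\|(a_0\nabla\varphi_0)(-1)\|_{L^2(\R^n)}\in(0,\infty).
\]
As $U(t)$ is bounded in $L^2$, and $J^2|x|^{N-1}=1$ in case (S), this proves (i). In Theorems \ref{theo-point} and \ref{theo-sphere}, we always have $\gamma>\frac{p+1}{2(p-1)}-\frac n4\geq0$.

Next, $\tau^\alpha|u_G|$ converges locally uniformly to $A$ in the variable $y/\tau^\beta$, by Proposition \ref{prop-app}(a) and \eqref{close}. Since $\|z(t)\|_{H^k}\leq\tau^K$ with $K$ large, we get (ii). The convergence is locally uniform if $k>\frac N2$.

Property (iii) holds with $u^*=u_G(0)$. Indeed, $U$ is smooth up to $t=0$ away from $y=0$, we have $|U|\lesssim|y|^{-\alpha/\beta}\in L^2_{\rm loc}(\R^n)$, and $a_0(0,y)$ is a positive multiple of $|y|^{-\alpha/\beta}$.

Finally, conservation of mass and \eqref{close} give $\|u(t)\|_{L^2}=\|u^*\|_{L^2}=\|JU(0)\|_{L^2}+O(T)$. Since $m$ does not depend on $r_0$, this is as small as we wish if first $r_0$ and then $T$ are small. This completes the proof of the three theorems. \qed

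\end{document}
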